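\documentclass[reqno,oneside]{amsart}
\usepackage[textwidth=16.1cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathbb K}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\title{Global regularity for thermoviscoelastic solids and plates with linear thermal expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
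We study Kelvin--Voigt solids with constant heat capacity and a thermal stress that is linear in the temperature, keeping both the viscous heating and the adiabatic term. The conserved energy of this system is critical in dimension two and supercritical in dimension three. In dimension two we prove that a unique global solution exists for data of any size, with or without inertia and for anisotropic, heterogeneous materials, and that smooth data give smooth solutions. The method also yields global existence and uniqueness for a fully coupled von K\'arm\'an plate. In dimension three we prove global regularity for the quasistatic periodic problem with isotropic viscosity and thermal expansion. The main tools are a pigeonhole argument over temperature scales and a nonlocal maximum principle for the Newtonian potential of the temperature.
\end{abstract}

\maketitle

\section{Introduction}

A viscous solid heats up when it is deformed, and it deforms when it is heated. Whether this feedback can concentrate heat and create a singularity in finite time is a basic question for any thermomechanical theory that conserves energy. In more than one space dimension, most existence results avoid the question by weakening the coupling at high temperature. Here we keep the classical constitutive laws. We exclude singularities in dimension two, and for a quasistatic problem in dimension three.

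We first recall the model. Let $u$ be the displacement, $e(u)$ its symmetrized gradient, and $\theta\ge0$ the absolute temperature. The free energy $\frac12\C e:e-\theta\,\B:e-c_V\theta(\log\theta-1)$, the Kelvin--Voigt rheology, and Fourier's law lead to
\begin{align}
\varrho\,\ddot u-\diver\big(\D e(\dot u)+\C e(u)-\theta\B\big)&=f,\label{mech}\\
c_V\,\dot\theta-\diver(\K\nabla\theta)&=\D e(\dot u):e(\dot u)-\theta\,\B:e(\dot u).\label{heat}
\end{align}
The tensors $\C$, $\D$, $\B$, $\K$ describe elasticity, viscosity, thermal expansion, and heat conduction. The constant $c_V$ is the heat capacity, and $\varrho\ge0$ is the mass density, with $\varrho=0$ in the \emph{quasistatic} case. The two terms on the right of \eqref{heat} are the \emph{viscous heating} and the \emph{adiabatic term}. Apart from the lower order term $\C e(u)$, the system is invariant under the scaling
\[
(\dot u,\theta)(t,x)\mapsto\big(r\,\dot u(r^2t,rx),\ r^2\theta(r^2t,rx)\big).
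\]
The energy controls $\theta$ in $L^1$. As for the Navier--Stokes equations, it is therefore critical for $d=2$ and supercritical for $d=3$. It does not directly bound the total viscous heating, because heat can be turned back into work.

For $d=1$, the theory of global smooth solutions goes back to {\sc Dafermos} and {\sc Hsiao} \cite{Daf,DH}. For $d\ge2$, solutions are known for short times \cite{BB} and for small data \cite{Shi}. Large data have been treated after changing the model: {\sc Blanchard and Guib\'e} \cite{BG} take a thermal stress of sublinear growth, while {\sc Roub\'\i\v cek} \cite{Rou} and {\sc Paw\l ow and Zaj\k aczkowski} \cite{PZ} let the heat capacity grow with the temperature. See also \cite{MG} for temperature-dependent viscosities. The closest earlier result is due to {\sc Winkler} \cite{Win}. He describes the large-data solvability of \eqref{mech}--\eqref{heat} for $d\ge2$ as a standing open problem, and he constructs global solutions in a generalized sense. We know of no uniqueness or regularity theorem for arbitrary large data and $d\ge2$, with or without inertia.

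The same obstacle shapes the theory at finite strains and for thin bodies. The model of {\sc Mielke and Roub\'\i\v cek} \cite{MR} requires the thermal stress to saturate at high temperature. Starting from that model, and extending the isothermal result \cite{FK}, {\sc Badal, Friedrich, and Machill} \cite{BFM} derive thermoviscoelastic von K\'arm\'an plates. Each of their limit systems retains at most one of the two couplings, thermal stress or viscous heating. If both are kept, together with the adiabatic term, one obtains a plate model that conserves energy. This model is critical in the above sense.

Our results are as follows.
\begin{enumerate}[label=(\roman*)]
\item For $d=2$, the system \eqref{mech}--\eqref{heat} has a unique global solution for data of any size. The domain may be Lipschitz, the tensors may be bounded and measurable, and $\varrho\ge0$ is arbitrary. In a smooth setting the solution is smooth (Theorem~\ref{thm:2d}).
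\item The fully coupled quasistatic von K\'arm\'an plate has a unique global solution for data of any size (Theorem~\ref{thm:plate}).
\item For $d=3$ and $\varrho=0$, with isotropic $\D$ and $\B$, all smooth periodic data give global smooth solutions (Theorem~\ref{thm:3d}).
\end{enumerate}
The three-dimensional problem with inertia, with anisotropic viscosity, or with a clamped boundary remains open. Moreover, we take the plate model in (ii) as given and do not derive it from three dimensions.

We now explain the ideas and where they come from. In dimension two we start from the inequality $c_V\dot\theta-\diver(\K\nabla\theta)\ge-C\theta^2$, which is well known as a tool for proving positivity, see e.g.\ \cite{FPR}. We use it to obtain an \emph{upper} bound. It says that heat stored at temperature $\lambda$ over a length $\lambda^{-1/2}$ survives for a time $1/\lambda$. A solution that concentrates would thus leave a fixed amount of energy behind at each scale, and finite energy allows only finitely many such scales. The entropy production and Trudinger's inequality show that no scale can be skipped. The counting of scales is modelled on {\sc Tao}'s quantitative version \cite{Tao} of the Navier--Stokes regularity criterion in \cite{ESS}, with a comparison principle in place of Carleman estimates. The use of Trudinger's inequality is familiar from chemotaxis \cite{NSY}.

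In dimension three a new controlled quantity is needed. Let $\psi$ be the Newtonian potential of $\theta$. The leading part of the heat source is a nonnegative multiple of $|\nabla^2\psi|^2-(\Delta\psi)^2$. This expression has no sign. We show, however, that its truncated Newtonian potential has a sign at any point where $\psi$ is about to violate a H\"older-type bound with a small exponent. This maximum principle (Proposition~\ref{prop:max}) is the main new ingredient. Its formulation follows the method of moduli of continuity of {\sc Kiselev, Nazarov, and Volberg} \cite{KNV}. Potentials of the total mass play a related role for quadratic reaction--diffusion systems \cite{CGV,FMT}, where they solve a local equation. The elastic stress produces a memory term, which we control by an estimate in the manner of {\sc Foias, Guillop\'e, and Temam} \cite{FGT}.

Section~\ref{sec:model} contains the precise statements. The maximum principle is proved in Section~\ref{sec:max}. Sections~\ref{sec:2d} and~\ref{sec:3d} treat dimensions two and three, respectively. Section~\ref{sec:2d} can be read on its own.

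\section{The model and main results}\label{sec:model}

\subsection*{Notation}
We write $\|\cdot\|_p$ for the $L^p$-norm in space and $L^p_+$ for the nonnegative functions in $L^p$. A dot denotes the time derivative, $a\odot b=\frac12(a\otimes b+b\otimes a)$, and $B_r$ is the ball of radius $r$ around the origin. Functions on $\T^3=\R^3/\mathbb Z^3$ are regarded as periodic functions on $\R^3$, and $\bar\theta$ is the mean of $\theta$ over $\T^3$. Constants $c,C>0$ may change from line to line.

\subsection{The material}
After rescaling $\theta$, $\B$, and $\K$, we may take $c_V=1$. We always assume:
\begin{enumerate}[label=(A.\arabic*)]
\item\label{A1} $\C$ and $\D$ are bounded measurable functions of $x$ with values in the symmetric linear maps on $\R^{d\times d}_{\rm sym}$, and they are uniformly positive definite.
\item\label{A2} $\B$ and $\K$ are bounded measurable functions of $x$ with values in $\R^{d\times d}_{\rm sym}$, and $\K$ is uniformly positive definite.
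\end{enumerate}

\subsection{The two-dimensional setting}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with insulated boundary. Let $A=-\diver(\K\nabla\,\cdot)$ be the Neumann operator and $S(t)=e^{-tA}$. The operators $S(t)$ are self-adjoint, preserve positivity and integrals, and are contractions on every $L^p$. They satisfy
\begin{equation}\label{ultra}
\|S(t)h\|_p\le Ct^{-(1-1/p)}\|h\|_1\qquad\text{for }0<t\le1,\ 1\le p\le\infty,
\end{equation}
see \cite[Chapters 4 and 6]{Ouh}. For an integrable source $g$, we understand the equation $\dot\theta+A\theta=g$ in the usual sense,
\begin{equation}\label{duhamel}
\theta(t)=S(t)\theta_0+\int_0^tS(t-s)g(s)\di s.
\end{equation}
The load $f$ belongs to $W^{1,1}(0,T;L^2)$ for every $T$, and we set $[f]_T=\|f(0)\|_2+\int_0^T\|\dot f\|_2\di t$.

\begin{definition}[Solution for a solid]\label{def:solid}
Let $u_0,u_1\in H^1_0(\Omega;\R^2)$ and $\theta_0\in L^2_+(\Omega)$. A pair $(u,\theta)$ is a \emph{solution} of \eqref{mech}--\eqref{heat} on $[0,T]$ if
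\[
u\in W^{1,8}(0,T;H^1_0),\qquad\varrho\ddot u\in L^8(0,T;H^{-1}),\qquad\theta\in C([0,T];L^2_+),
\]
if \eqref{mech} holds in $H^{-1}$ with $u(0)=u_0$ and $\varrho\dot u(0)=\varrho u_1$, and if \eqref{duhamel} holds with $g$ the right-hand side of \eqref{heat}. Its \emph{energy} is
\[
\mathcal E=\int_\Omega\Big(\frac\varrho2|\dot u|^2+\frac12\C e(u):e(u)+\theta\Big)\di x.
\]
\end{definition}

\subsection*{Equations for von K\'arm\'an plates}
A plate with mid-surface $\Omega$ has an in-plane displacement $u$ and a deflection $v$. As in \cite{BFM}, it is clamped on a nonempty open part $\Gamma_D$ of $\partial\Omega$. Thus $(u,v)$ lies in
\[
\mathcal V=\{(u,v)\in H^1(\Omega;\R^2)\times H^2(\Omega):\ u=0,\ v=0,\ \nabla v=0\text{ on }\Gamma_D\}.
\]
The membrane strain and stress are $G=e(u)+\frac12\nabla v\otimes\nabla v$ and $\Sigma=\D\dot G+\C G-\theta\B$. The equations are
\begin{gather}
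\diver\Sigma=0,\qquad\tfrac1{12}\diver\diver\big(\D\nabla^2\dot v+\C\nabla^2v\big)-\diver(\Sigma\nabla v)=f,\label{platemech}\\
\dot\theta-\diver(\K\nabla\theta)=\D\dot G:\dot G+\tfrac1{12}\D\nabla^2\dot v:\nabla^2\dot v-\theta\,\B:\dot G.\label{plateheat}
\end{gather}

\begin{definition}[Solution for a plate]\label{def:plate}
Let $(u_0,v_0)\in\mathcal V$ and $\theta_0\in L^2_+(\Omega)$. A \emph{solution} of \eqref{platemech}--\eqref{plateheat} on $[0,T]$ consists of $(u,v)\in C^1([0,T];\mathcal V)$ and $\theta\in C([0,T];L^2_+)$ with these initial values, such that
\begin{equation}\label{plateweak}
\int_\Omega\Sigma:\big(e(\varphi_u)+\nabla v\odot\nabla\varphi_v\big)+\tfrac1{12}\big(\D\nabla^2\dot v+\C\nabla^2v\big):\nabla^2\varphi_v\di x=\int_\Omega f\varphi_v\di x
\end{equation}
for all $(\varphi_u,\varphi_v)\in\mathcal V$ and all $t$, and such that \eqref{duhamel} holds with $g$ the right-hand side of \eqref{plateheat}. Its \emph{energy} is $\mathcal E=\phi^{\rm el}(u,v)+\int_\Omega\theta\di x$, where
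\[
\phi^{\rm el}(u,v)=\int_\Omega\tfrac12\C G:G+\tfrac1{24}\C\nabla^2v:\nabla^2v\di x.
\]
\end{definition}

\subsection{The three-dimensional setting}
For $d=3$ we work on $\T^3$, with $u$ and $f$ of zero spatial mean. We assume in addition:
\begin{enumerate}[label=(A.\arabic*),start=3]
\item\label{A3} $\D e=2\mu_1e+\mu_2(\operatorname{tr}e)\Id$ and $\B=\beta\,\Id$ with constants $\mu_1,\mu_2,\beta$. The tensor $\K$ is constant and $\C$ is smooth.
\end{enumerate}
Neither $\C$ nor $\K$ has to be isotropic. By \ref{A1}, both $\mu_1$ and $\nu\coloneqq2\mu_1+\mu_2$ are positive.

\subsection{Main results}

\begin{theorem}[Two-dimensional solids]\label{thm:2d}
Assume \ref{A1}--\ref{A2}, $d=2$, and $\varrho\ge0$. For all data as in Definition~\ref{def:solid} and every $T>0$, the system \eqref{mech}--\eqref{heat} has exactly one solution on $[0,T]$. It satisfies $\dot{\mathcal E}=\int_\Omega f\cdot\dot u\di x$ and
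\begin{equation}\label{universal}
\|\theta(t)\|_2\le C\big(1+t^{-1/2}\big)\qquad\text{for }0<t\le T,
\end{equation}
where $C$ depends only on $\Omega$, the material, and upper bounds for $\mathcal E(0)$ and $[f]_T$. If $\partial\Omega$, the tensors, and the data are $C^\infty$ and satisfy the compatibility conditions of all orders at $\{0\}\times\partial\Omega$, then $u$ and $\theta$ are $C^\infty$ on $[0,T]\times\overline\Omega$.
\end{theorem}

For a constant load, the bound \eqref{universal} is thus uniform in time.

\begin{theorem}[Fully coupled plates]\label{thm:plate}
Assume \ref{A1}--\ref{A2}. For all data as in Definition~\ref{def:plate} and every $T>0$, the system \eqref{platemech}--\eqref{plateheat} has exactly one solution on $[0,T]$. It satisfies $\dot{\mathcal E}=\int_\Omega f\dot v\di x$ and \eqref{universal}, with $C$ now also depending on $\Gamma_D$.
\end{theorem}

\begin{theorem}[Three-dimensional quasistatic solids]\label{thm:3d}
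Assume \ref{A1}--\ref{A3} and $\varrho=0$. Let $u_0$ and $\theta_0\ge0$ be smooth on $\T^3$, and let $f$ be smooth on $[0,\infty)\times\T^3$, with $u_0$ and $f$ of zero spatial mean. Then \eqref{mech}--\eqref{heat} has exactly one smooth solution on $[0,\infty)\times\T^3$ with these initial values and $u$ of zero mean. It satisfies $\theta\ge0$.
\end{theorem}

\section{A maximum principle for the thermal potential}\label{sec:max}

This section concerns functions of $x$ alone. For a function $W$ of three variables, set
\begin{equation}\label{Q}
Q(W)\coloneqq|\nabla^2W|^2-(\Delta W)^2=\Delta|\nabla W|^2-\diver\diver(\nabla W\otimes\nabla W).
\end{equation}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $y\in\R^3\setminus\{0\}$ define
\[
k(y)=\frac1{4\pi}\int_{|y|}^\infty\frac{\chi(s)}{s^2}\di s,\qquad\eta(y)=-\frac{\chi'(|y|)}{4\pi|y|^2},\qquad k_r(y)=\frac1rk\Big(\frac yr\Big),\qquad\eta_r(y)=\frac1{r^3}\eta\Big(\frac yr\Big).
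\]
Then $\eta$ is a smooth probability density supported in $\{\frac12\le|y|\le1\}$, and $k_r$ is a nonnegative kernel supported in $\overline{B_r}$. Direct computation gives
\begin{equation}\label{kernel}
-\Delta k_r=\delta_0-\eta_r,\qquad\frac1{4\pi|y|}-\frac1{2\pi r}\le k_r(y)\le\frac1{4\pi|y|},\qquad\partial_rk_r\ge\frac1{4\pi r^2}\mathbf 1_{B_{r/2}}.
\end{equation}
Given $\theta$ on $\T^3$, let $\psi$ be the zero-mean solution of $\Delta\psi=\theta-\bar\theta$. We call $P_r\coloneqq k_r*\theta$ the \emph{thermal potential} at scale $r$.

\begin{proposition}[Nonlocal maximum principle]\label{prop:max}
There is a universal exponent $\alpha\in(0,\frac12]$ with the following property. Let $\theta\in C^\infty(\T^3)$ be nonnegative, and let $\delta\ge0$ and $M>0$ with $\alpha M\ge\bar\theta$. Suppose that
\begin{equation}\label{modulus}
P_s(x)\le\delta+Ms^\alpha\qquad\text{for all }x\in\T^3,\ s\in(0,1],
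\end{equation}
with equality at $x=x_0$ and $s=r$. Then $\big(k_r*Q(\psi)\big)(x_0)\le0$.
\end{proposition}

The proof rests on an exact identity.

\begin{lemma}\label{lem:identity}
Let $W\in C^\infty(\overline{B_1})$ with $W(0)=0$ and $\nabla W(0)=0$. Write $s=|y|$, and let $W_s$ be the radial derivative. Then
\begin{equation}\label{identity}
\int k\,Q(W)\di y=-\frac1{4\pi}\int\frac{\chi(s)}{s^3}\Big(W\Delta W+3\Big(W_s-\frac Ws\Big)^2\Big)\di y+\int\eta\Big(|\nabla W|^2-W_s^2+\frac{WW_s}s-\frac32\frac{W^2}{s^2}\Big)\di y.
\end{equation}
\end{lemma}

\begin{proof}
Since $W=O(s^2)$ and $\nabla W=O(s)$, all integrals below converge absolutely, and no boundary terms arise at the origin. With $\hat y=y/s$ we have
\[
4\pi\nabla^2k=-\chi s^{-3}(\Id-3\hat y\otimes\hat y)-\chi's^{-2}\,\hat y\otimes\hat y\qquad\text{for }y\ne0.
\]
Integrating the second form of \eqref{Q} by parts twice, we find
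\[
\int k\,Q(W)=\frac1{4\pi}\int\frac\chi{s^3}\big(|\nabla W|^2-3W_s^2\big)+\int\eta\big(|\nabla W|^2-W_s^2\big).
\]
One more integration by parts gives
\[
\frac1{4\pi}\int\frac\chi{s^3}|\nabla W|^2=-\frac1{4\pi}\int\frac\chi{s^3}W\Delta W+\frac3{4\pi}\int\frac\chi{s^3}\frac{WW_s}s+\int\eta\,\frac{WW_s}s.
\]
Finally, $W_s(W_s-W/s)=(W_s-W/s)^2+\frac s2\partial_s(W/s)^2$. Integrating in polar coordinates, we obtain
\[
\frac1{4\pi}\int\frac\chi{s^3}W_s\Big(W_s-\frac Ws\Big)=\frac1{4\pi}\int\frac\chi{s^3}\Big(W_s-\frac Ws\Big)^2+\frac12\int\eta\,\frac{W^2}{s^2}.
\]
The three formulas combine to \eqref{identity}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
We may take $x_0=0$. Put
\[
\omega=\delta+Mr^\alpha=P_r(0),\qquad m=\alpha Mr^\alpha\le\alpha\omega.
\]
Note that $\bar\theta\le\alpha M\le mr^{-1/2}\le mr^{-2}$. All constants in this proof are universal. In particular, they do not depend on $\alpha\in(0,\frac12]$.

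\textit{Step 1 (Little mass at the scales above $r$):} We claim that
\begin{equation}\label{mass}
\int_{B_R}\theta\le CmR\,(R/r)^{1/2}\qquad\text{for }r\le R\le2.
\end{equation}
For $R\ge\frac14$ this follows from $\bar\theta\le mr^{-1/2}$. For $R\le\frac14$ we use \eqref{kernel}, the monotonicity of $P_s$ in $s$, and \eqref{modulus}:
\[
\frac1{16\pi R}\int_{B_R}\theta\le P_{4R}(0)-P_{2R}(0)\le P_{4R}(0)-P_r(0)\le Mr^\alpha\big((4R/r)^\alpha-1\big)\le2m\,(4R/r)^{1/2}.
\]
The last step is the inequality $t^\alpha-1\le2\alpha t^{1/2}$ for $t\ge1$.

The Green function $\mathcal G$ of $\T^3$ satisfies $|\nabla^2(\eta_r*\mathcal G)(z)|\le C(r+\dist(z,\mathbb Z^3))^{-3}$. Summing \eqref{mass} over dyadic annuli, we get
\begin{equation}\label{ambient}
|\nabla^2(\eta_r*\psi)|\le C\int_{B_1}\frac{\theta(z)}{(r+|z|)^3}\di z\le\frac{Cm}{r^2}\qquad\text{on }B_r.
\end{equation}

Next, let $\theta_1=\theta\mathbf 1_{B_{2r}}$ and $p=k_r*\theta_1$. Then $p$ has compact support, $0\le p\le P_r\le\omega$, and $p=P_r$ on $B_r$. Therefore
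\begin{equation}\label{gradP}
\int_{B_r}|\nabla P_r|^2\le\int_{\R^3}|\nabla p|^2=\int_{\R^3}p\,(\theta_1-\eta_r*\theta_1)\le\omega\int_{B_{2r}}\theta\le Cm\omega r.
\end{equation}

\textit{Step 2 (Rescaling):} For $y\in\overline{B_1}$ define
\[
\vartheta(y)=r^2\theta(ry),\qquad W(y)=\psi(ry)-\psi(0)-r\nabla\psi(0)\cdot y+\tfrac16\bar\theta r^2|y|^2,\qquad U(y)=\omega-P_r(ry).
\]
Then $\Delta W=\vartheta\ge0$. By \eqref{kernel} and \eqref{mass},
\begin{equation}\label{averages}
\int\eta W=\int k\vartheta=\omega,\qquad\int_{B_1}\frac{\vartheta}{|y|}\le4\pi\omega+2\int_{B_1}\vartheta\le C\omega.
\end{equation}
The hypothesis gives $0\le U\le\omega$ and $U(0)=0$, and hence $\nabla U(0)=0$. Thus $V=W-U$ vanishes at the origin together with its gradient. Since $P_r$ and $\eta_r*\psi-\psi$ differ by a constant,
\[
\nabla^2V(y)=r^2\nabla^2(\eta_r*\psi)(ry)+\tfrac13\bar\theta r^2\Id.
\]
By \eqref{ambient}, $|\nabla^2V|\le Cm$ on $B_1$. Together with \eqref{gradP} this yields
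\begin{equation}\label{Wbounds}
-Cm|y|^2\le W\le C\omega\quad\text{on }B_1,\qquad\int_{B_1}|\nabla W|^2\le Cm\omega.
\end{equation}

\textit{Step 3 (Conclusion):} We estimate the terms in \eqref{identity}. By \eqref{averages} and \eqref{Wbounds},
\[
-\int\frac\chi{s^3}W\Delta W\le Cm\int_{B_1}\frac\vartheta s\le Cm\omega,\qquad\int\eta\Big(|\nabla W|^2+\frac{|WW_s|}s\Big)\le C\omega\sqrt{m\omega}.
\]
Jensen's inequality gives $\int\eta W^2/s^2\ge(\int\eta W)^2=\omega^2$. We drop the remaining terms, which are nonpositive, and obtain $\int kQ(W)\le(C\sqrt\alpha-\frac32)\omega^2$.

Expanding the squares in $Q(W)$ shows that
\[
r^4Q(\psi)(ry)=Q(W)(y)+\tfrac43\bar\theta r^2\vartheta(y)-\tfrac23\bar\theta^2r^4.
\]
Hence
\[
r^2\big(k_r*Q(\psi)\big)(0)\le\int kQ(W)+\tfrac43m\omega\le\big(C\sqrt\alpha-\tfrac32\big)\omega^2.
\]
The right-hand side is negative if $\alpha$ is small enough.
\end{proof}

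\section{A priori bounds and global solutions in two dimensions}\label{sec:2d}

We treat solids and plates together. In both cases the heat source has the form
\begin{equation}\label{source}
g=\xi-\theta b\qquad\text{with}\qquad b^2\le L\xi.
\end{equation}
Here $\xi\ge0$ is the viscous heating, $b=\B:e(\dot u)$ or $b=\B:\dot G$, and $L$ depends only on the material.

\subsection{Local existence and auxiliary lemmas}

\begin{lemma}[Concave functions of the temperature]\label{lem:concave}
Let $\theta$ be given by \eqref{duhamel} with $\theta_0\in L^2$ and $g\in L^1((0,T)\times\Omega)$. Let $\Phi\colon\R\to\R$ be concave, with bounded and Lipschitz derivative. Then for $0\le s\le t\le T$,
\[
\Phi(\theta(t))\ge S(t-s)\Phi(\theta(s))+\int_s^tS(t-\sigma)\big(\Phi'(\theta)g\big)(\sigma)\di\sigma.
\]
\end{lemma}

\begin{proof}
If $g$ is bounded, then $\theta\in L^2(0,T;H^1)$ is a variational solution. Test the equation at time $\sigma$ with $\Phi'(\theta)S(t-\sigma)\varphi$, where $\varphi\in H^1\cap L^\infty$ is nonnegative. Since $\Phi''\le0$, the claim follows. In general, approximate $g$ in $L^1$ by bounded functions $g_n$. The corresponding $\theta_n$ converge to $\theta$ in $C([0,T];L^1)$, and $\Phi'(\theta_n)g_n\to\Phi'(\theta)g$ in $L^1$.
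\end{proof}

For a solid with $\varrho>0$ we need a linear estimate. Let $\mathcal A=-\diver\D e(\cdot)$ with Dirichlet conditions. By Korn's inequality, $\mathcal A$ is a positive self-adjoint isomorphism from $H^1_0$ to $H^{-1}$. Solutions of $\varrho\dot z+\mathcal Az=F$ satisfy
\begin{equation}\label{maxreg}
\|z\|_{L^8(t_0,t;H^1)}\le C\big(\|z(t_0)\|_{H^{3/4}(\R^2)}+\|F\|_{L^8(t_0,t;H^{-1})}\big),
\end{equation}
where $z(t_0)$ is extended by zero and $C$ does not depend on the interval.

Indeed, if $z(t_0)=0$, this is de Simon's theorem \cite{dS}: generators of bounded analytic semigroups on Hilbert spaces have maximal $L^q$-regularity for all $1<q<\infty$. If $F=0$, the spectral theorem and Minkowski's inequality bound the left-hand side by $C\|\mathcal A^{3/8}z(t_0)\|_2$. This is the norm of $[L^2,H^1_0]_{3/4}$, which is equivalent to the $H^{3/4}(\R^2)$-norm of the zero extension \cite[Theorems 3.29 and B.9]{McL}.

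\begin{lemma}[Local existence]\label{lem:local}
Both problems have a unique solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\theta(t)\|_2$ is unbounded on $[0,T_*)$. The energy balances of Theorems~\ref{thm:2d} and~\ref{thm:plate} hold.
\end{lemma}

\begin{proof}
\textit{Step 1 (The mechanical problem for a given temperature):} Fix $T$ and $\theta\in C([0,T];L^2)$. For a solid with $\varrho>0$, equation \eqref{mech} is a linear Volterra equation for $\dot u$. By \eqref{maxreg} it has a unique solution, and $\theta\mapsto\dot u\in L^8(0,T;H^1_0)$ is affine and continuous. For $\varrho=0$ it is a linear ordinary differential equation in $H^1_0$, and the same is true.

For a plate, write $q=(u,v)$. The part of \eqref{plateweak} that contains $\dot q$ is a bounded symmetric bilinear form $a_q$ on $\mathcal V$. It depends polynomially on $q$, and $a_q(\dot q,\dot q)=\int_\Omega\xi$. Since $\dot G=e(\dot u)+\nabla v\odot\nabla\dot v$, the inequalities of Korn, Poincar\'e, and Sobolev give
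\[
\|\dot q\|_{\mathcal V}^2\le C(1+\|v\|_{H^2}^2)\,a_q(\dot q,\dot q).
\]
Thus \eqref{plateweak} is an ordinary differential equation in $\mathcal V$, whose right-hand side is Lipschitz in $(q,\theta)$ on bounded subsets of $\mathcal V\times L^2$. Testing with $\dot q$ gives
\begin{equation}\label{platebalance}
\ddt\phi^{\rm el}(q)+\int_\Omega\xi=\int_\Omega(\theta b+f\dot v)\le\frac12\int_\Omega\xi+C\big(\|\theta\|_2^2+\|f\|_2^2\big).
\end{equation}
The sublevel sets of $\phi^{\rm el}$ are bounded in $\mathcal V$, so $q$ exists on $[0,T]$.

In all cases, therefore, the map $\theta\mapsto g[\theta]\coloneqq\xi-\theta_+b$ is causal. It is Lipschitz on bounded sets from $C([0,T];L^2)$ to $L^4(0,T;L^1)$.

\textit{Step 2 (Fixed point):} By \eqref{ultra} and H\"older's inequality,
\[
\Big\|\int_s^tS(t-\sigma)g(\sigma)\di\sigma\Big\|_2\le C(t-s)^{1/4}\|g\|_{L^4(s,t;L^1)}\qquad\text{for }0\le t-s\le1.
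\]
The contraction principle shows that a solution of \eqref{duhamel} with $g=g[\theta]$, given on $[0,s]$ for some $0\le s<T$, has a unique continuation. The length of the continuation depends only on $T$, the data, and $\sup_{[0,s]}\|\theta\|_2$. This gives the maximal solution and the blow-up criterion.

Apply Lemma~\ref{lem:concave} with $\Phi(\theta)=1-(1+\min\{\theta,0\}^2)^{1/2}$. Since $\Phi'(\theta)g[\theta]=\Phi'(\theta)\xi\ge0$, we obtain $\theta\ge0$. Finally, test the mechanical equation with the velocity, and add the identity $\ddt\int\theta=\int g$. This gives the energy balance.
\end{proof}

From now on we fix $T<T_*$. Integrate the work of $f$ by parts in time, and use that $\mathcal E$ controls $\|u\|_2^2$ for a solid and $\|v\|_2^2$ for a plate. We find a number $E\ge1$, depending only on $\Omega$, $\Gamma_D$, the material, and upper bounds for $\mathcal E(0)$ and $[f]_T$, such that
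\begin{equation}\label{E}
\mathcal E(t)\le E,\qquad\|f(t)\|_2\le E\qquad\text{on }[0,T].
\end{equation}
In particular, $\|\theta(t)\|_1\le E$. Until the end of Section~\ref{sec:apriori}, constants depend only on $\Omega$, $\Gamma_D$, the material, and $E$, unless stated otherwise. For $\lambda\ge1$ put
\[
z_\lambda=\frac{\lambda\theta}{\lambda+\theta},\qquad\ell_\lambda=\log\Big(1+\frac\theta\lambda\Big).
\]

\begin{lemma}[Cooling rate and entropy production]\label{lem:cool}
Let $\lambda\ge1$ and $0\le s\le t\le T$ with $t-s\le1/\lambda$. Then
\begin{gather}
z_\lambda(t)\ge e^{-L/4}S(t-s)z_\lambda(s),\label{cool}\\
\int_s^t\!\!\int_\Omega\Big(|\nabla\ell_\lambda|^2+\frac\xi{\lambda+\theta}\Big)\di x\di\sigma\le\frac C\lambda.\label{entropy}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{source} we have $g\ge-\frac L4\theta^2$. Take $\Phi(\theta)=\lambda\theta/(\lambda+\theta)$, extended linearly to $\theta<0$. Then
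\[
\Phi'(\theta)g\ge-\tfrac L4z_\lambda^2\ge-\tfrac L4\lambda z_\lambda.
\]
For bounded $\varphi\ge0$, let $h(\sigma)=\int_\Omega\varphi\,S(t-\sigma)z_\lambda(\sigma)\di x$. Lemma~\ref{lem:concave} gives
\[
h(\sigma_2)\ge h(\sigma_1)-\tfrac L4\lambda\int_{\sigma_1}^{\sigma_2}h\qquad\text{for }s\le\sigma_1\le\sigma_2\le t.
\]
Hence $e^{L\lambda\sigma/4}h(\sigma)$ is nondecreasing, which proves \eqref{cool}.

For \eqref{entropy}, test the approximate equations from the proof of Lemma~\ref{lem:concave} with $(\lambda+(\theta_n)_+)^{-1}$. By lower semicontinuity,
\[
\int_s^t\!\!\int_\Omega\Big(\K\nabla\ell_\lambda\cdot\nabla\ell_\lambda+\frac g{\lambda+\theta}\Big)\le\int_\Omega\ell_\lambda(t)-\int_\Omega\ell_\lambda(s)\le\frac E\lambda.
\]
It remains to use $g\ge\frac12\xi-\frac L2\theta^2$ and $\theta^2/(\lambda+\theta)\le\theta$.
\end{proof}

The next lemma is the only further information that we need from the mechanical equations.

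\begin{lemma}[Mechanical response]\label{lem:response}
For each $K\ge1$ there is a constant $C_K$ with the following property. Let $t_0\in[0,T)$ lie outside a fixed null set, let $\lambda\ge1$, and let $t_0<t\le\min\{t_0+1/\lambda,T\}$. If
\[
\int_\Omega\frac{\xi(t_0)}{\lambda+\theta(t_0)}\di x\le K,\qquad\|\theta(t_0)\|_4\le K\lambda^{3/4},\qquad\sup_{[t_0,t]}\|\theta\|_2\le K\lambda^{1/2},
\]
then $\|g\|_{L^4(t_0,t;L^1)}\le C_K\lambda^{3/4}$.
\end{lemma}

\begin{proof}
Since $|g|\le C(\xi+\theta^2)$, it suffices to estimate $\xi$. For a plate, and for a solid with $\varrho=0$, we test the mechanical equation with the velocity. The elastic stresses are bounded in $L^2$ by \eqref{E}. So $\|\xi\|_1\le C(1+\|\theta\|_2^2)$ at almost every time, and the claim follows.

Now let $\varrho>0$. For almost every $t_0$, the velocity $z=\dot u(t_0)$ lies in $H^1_0$. We extend it by zero. We have
\[
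|e(z)|\le Ch\big(\lambda^{1/2}+\theta(t_0)^{1/2}\big),\qquad\text{where }h^2=\frac{\xi(t_0)}{\lambda+\theta(t_0)}.
\]
Thus $e(z)=e_1+e_2$ with $\|e_1\|_2\le C_K\lambda^{1/2}$ and $\|e_2\|_{8/5}\le C\|h\|_2\|\theta(t_0)\|_4^{1/2}\le C_K\lambda^{3/8}$. We use the pointwise bound $|\zeta|^2|\hat z(\zeta)|^2\le2|\widehat{e(z)}(\zeta)|^2$ and the embedding $L^{8/5}(\R^2)\subset\dot H^{-1/4}(\R^2)$. Splitting the frequencies at $|\zeta|=\lambda^{1/2}$, we get
\[
\|z\|_{H^{3/4}(\R^2)}^2\le C\big(\lambda^{3/4}\|z\|_2^2+\lambda^{-1/4}\|e_1\|_2^2+\|e_2\|_{8/5}^2\big)\le C_K\lambda^{3/4}.
\]
Here $\|z\|_2$ is bounded by \eqref{E}. The function $F=\diver(\C e(u)-\theta\B)+f$ satisfies $\|F\|_{H^{-1}}\le C_K\lambda^{1/2}$ on $[t_0,t]$. Hence \eqref{maxreg} gives $\|\dot u\|_{L^8(t_0,t;H^1)}\le C_K\lambda^{3/8}$, and so $\|\xi\|_{L^4(t_0,t;L^1)}\le C_K\lambda^{3/4}$.
\end{proof}

\subsection{The a priori bound for the temperature}\label{sec:apriori}

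\begin{proposition}\label{prop:apriori}
For every $t_1\in(0,T]$ we have $\|\theta(t_1)\|_2\le C(1+t_1^{-1/2})$.
\end{proposition}

\begin{proof}
Let $\eps\in(0,1)$ be a parameter, to be fixed at the end. The constants below depend neither on $\eps$ nor on the scale $\lambda$ chosen in Step~1.

\textit{Step 1 (A scale that carries little heat):} Since $\int_0^\infty\theta^2(\lambda+\theta)^{-2}\di\lambda=\theta$, we have
\[
\int_1^\infty\frac{\|z_\lambda(t_1)\|_2^2}{\lambda}\,\frac{\mathrm d\lambda}\lambda\le E.
\]
Put $\lambda_0=\max\{1,1/t_1\}$. Then there is $\lambda\in[\lambda_0,\lambda_0e^{E/\eps^2}]$ with $\|z_\lambda(t_1)\|_2\le\eps\lambda^{1/2}$. Fix this $\lambda$ and let $J=[t_1-1/\lambda,t_1]\subset[0,T]$. By \eqref{cool} and the contractivity of $S$,
\begin{equation}\label{gap}
\|S(1/\lambda)z_\lambda(t)\|_2\le\|S(t_1-t)z_\lambda(t)\|_2\le C\eps\lambda^{1/2}\qquad\text{for all }t\in J.
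\end{equation}

\textit{Step 2 (A time without concentration):} By \eqref{entropy}, there is $t_0\in J\setminus\{t_1\}$, outside the null set of Lemma~\ref{lem:response}, at which
\[
\int_\Omega\Big(|\nabla\ell_\lambda|^2+\frac\xi{\lambda+\theta}\Big)\di x\le C.
\]
Write $\ell=\ell_\lambda(t_0)$. Since $\log(1+s)\le\sqrt s$, we have $\|\ell\|_2^2\le E/\lambda$, and so $\|\ell\|_{H^1}\le C$. We use Trudinger's inequality in the form
\[
\|\ell\|_p\le C\sqrt p\,\|\ell\|_2^{2/p}\|\ell\|_{H^1}^{1-2/p}\qquad\text{for }2\le p<\infty,
\]
with $C$ independent of $p$. It is proved on $\R^2$ in \cite{Oza} and carries over to $\Omega$ by extension. It gives
\[
\lambda^{-4}\|\theta(t_0)\|_4^4=\int_\Omega(e^\ell-1)^4\le\int_\Omega\ell^4e^{4\ell}\le\|\ell\|_2^2\sum_{j\ge0}\frac{4^j}{j!}\,C^{j+4}(j+4)^{(j+4)/2}\le\frac C\lambda.
\]
Interpolating with $\|\theta(t_0)\|_1\le E$, we find a constant $K\ge2$, independent of $\eps$ and $\lambda$, such that
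\begin{equation}\label{goodtime}
\int_\Omega\frac{\xi(t_0)}{\lambda+\theta(t_0)}\di x\le K,\qquad\|\theta(t_0)\|_p\le\frac K2\lambda^{1-1/p}\quad\text{for }1\le p\le4.
\end{equation}

\textit{Step 3 (Continuity argument):} We claim that $\|\theta\|_2<K\lambda^{1/2}$ on $[t_0,t_1]$ if $\eps$ is small. Otherwise, let $t\in(t_0,t_1]$ be the first time with $\|\theta(t)\|_2=K\lambda^{1/2}$. Lemma~\ref{lem:response} gives $\|g\|_{L^4(t_0,t;L^1)}\le C\lambda^{3/4}$. By \eqref{duhamel}, \eqref{ultra}, and \eqref{goodtime},
\[
\|\theta(t)\|_3\le\|\theta(t_0)\|_3+C\int_{t_0}^t(t-s)^{-2/3}\|g(s)\|_1\di s\le C\lambda^{2/3}.
\]
For $N\ge1$ we have $\theta\le(1+N)z_\lambda+\theta\mathbf 1_{\{\theta>N\lambda\}}$. At time $t$, the $L^2$-norm of the last term is at most $(N\lambda)^{-1/2}\|\theta(t)\|_3^{3/2}\le CN^{-1/2}\lambda^{1/2}$. Take $N=\eps^{-2/3}$. Then \eqref{gap} and the positivity of $S$ yield
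\[
\|S(1/\lambda)\theta(t)\|_2\le C\eps^{1/3}\lambda^{1/2}.
\]

Let $\Pi$ be the spectral projection of $A$ onto $(n\lambda,\infty)$, where $n\ge1$. The last estimate gives
\[
\|(1-\Pi)\theta(t)\|_2\le Ce^n\eps^{1/3}\lambda^{1/2}.
\]
By \eqref{ultra}, we have $\|\Pi S(\sigma)h\|_2\le Ce^{-n\lambda\sigma/2}\sigma^{-1/2}\|h\|_1$ for $0<\sigma\le1$. Hence \eqref{duhamel} and H\"older's inequality give
\[
\|\Pi\theta(t)\|_2\le\frac K2\lambda^{1/2}+C(n\lambda)^{-1/4}\lambda^{3/4}.
\]
Adding the two bounds, we obtain $K\le\frac K2+Cn^{-1/4}+Ce^n\eps^{1/3}$. This is false if we first fix $n$ large and then $\eps$ small, which proves the claim. In particular,
\[
\|\theta(t_1)\|_2\le Ke^{E/(2\eps^2)}\lambda_0^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{thm:2d} and~\ref{thm:plate}}

\begin{proof}
If $T_*$ were finite, the number $E$ in \eqref{E} could be chosen uniformly for $T<T_*$. Proposition~\ref{prop:apriori} would then contradict the blow-up criterion in Lemma~\ref{lem:local}. So $T_*=\infty$, and \eqref{universal} holds.

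It remains to prove the smoothness statement in Theorem~\ref{thm:2d}. This is now a linear bootstrap. We use the $L^p$ and Schauder estimates for the Neumann problem and for strongly elliptic and parabolic systems with Dirichlet conditions, see \cite{LSU,DK}. In each step the term $\C e(u)$, with $u=u_0+\int_0^t\dot u$, is handled by Volterra iteration.

Since $\theta\in L^\infty(0,T;L^2)$, de Simon's theorem, or the Lax--Milgram lemma if $\varrho=0$, gives $\dot u\in L^q(0,T;H^1_0)$ for all $q<\infty$. Hence $g\in L^q(0,T;L^1)$ for all $q<\infty$. By \eqref{ultra}, $\theta\in L^\infty(0,T;L^p)$ for all $p<\infty$. The $L^p$ estimates in divergence form for \eqref{mech} show that $\nabla\dot u$, and thus $g$, lies in $L^p((0,T)\times\Omega)$ for all $p<\infty$. Equation \eqref{heat} then gives $\dot\theta,\nabla^2\theta\in L^p((0,T)\times\Omega)$ for all $p<\infty$, so $\theta$ and $\nabla\theta$ are H\"older continuous. Applying the Schauder estimates alternately to \eqref{mech} and \eqref{heat} concludes the proof.
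\end{proof}

\section{A priori bounds and global solutions in three dimensions}\label{sec:3d}

In this section we assume the hypotheses of Theorem~\ref{thm:3d}.

\subsection{Local existence and structure of the heat source}
The operator $\mathcal A=-\diver\D e(\cdot)$ is invertible on vector fields of zero mean, and $\mathcal A\nabla\psi=-\nu\nabla\Delta\psi$. Let $\psi$ be the zero-mean solution of $\Delta\psi=\theta-\bar\theta$. Then \eqref{mech} is equivalent to
\begin{equation}\label{velocity}
\dot u=\frac\beta\nu\nabla\psi+w,\qquad w=\mathcal A^{-1}\big(\diver\C e(u)+f\big).
\end{equation}
For $s\ge2$, the right-hand sides of \eqref{velocity} and \eqref{heat} are Lipschitz functions of $(u,\theta)$ on bounded subsets of $H^{s+1}\times H^s$, with values in the same space. So there is a unique local solution in this space. The parabolic maximum principle gives $\theta\ge0$.

On bounded time intervals, \eqref{velocity} and Gronwall's inequality show, for all real $s\ge0$, that
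\begin{equation}\label{memory}
\|u(t)\|_{H^{s+1}}+\|w(t)\|_{H^{s+1}}\le C_s\Big(1+\int_0^t\|\theta\|_{H^s}\di\sigma\Big).
\end{equation}
For $s\ge2$, the heat source satisfies
\[
\|g\|_{H^s}\le C_s\big(\|\dot u\|_{H^3}+\|\theta\|_{H^2}\big)\big(\|\dot u\|_{H^{s+1}}+\|\theta\|_{H^s}\big).
\]
By Gronwall's inequality, all Sobolev norms thus stay bounded as long as $\int_0^t\|\theta\|_{H^2}$ does. Consequently the solution is smooth on a maximal interval $[0,T)$, and
\begin{equation}\label{criterion}
T<\infty\quad\Longrightarrow\quad\int_0^T\|\theta\|_{H^2}\di t=\infty.
\end{equation}

From now on we suppose that $T<\infty$. Constants may depend on $T$ and the data, but not on $t<T$. As in \eqref{E}, the energy balance gives
\begin{equation}\label{energy3}
\bar\theta+\|u\|_{H^1}+\|w\|_{H^1}\le C.
\end{equation}

We insert \eqref{velocity} into the heat source. By \ref{A3}, the terms without $w$ are
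\[
\frac{\beta^2}{\nu^2}\big(2\mu_1|\nabla^2\psi|^2+\mu_2(\Delta\psi)^2\big)-\frac{\beta^2}\nu(\Delta\psi+\bar\theta)\Delta\psi=\gamma\,Q(\psi)-\frac{\beta^2}\nu\bar\theta\Delta\psi,\qquad\gamma\coloneqq\frac{2\mu_1\beta^2}{\nu^2}\ge0.
\]
Therefore
\begin{equation}\label{structure}
\dot\theta-\K:\nabla^2\theta=g=\gamma\,Q(\psi)+\mathcal R,\qquad|\mathcal R|\le C\big(1+|\nabla w|\big)\big(1+|\nabla w|+|\nabla^2\psi|\big).
\end{equation}

\subsection{Bounds on the elastic remainder}

\begin{lemma}\label{lem:remainder}
There are constants $c_1,C_1>0$ such that
\begin{equation}\label{L2ineq}
\ddt\|\theta\|_2^2+c_1\|\theta\|_{H^1}^2\le C_1\big(1+\|\theta\|_3^3\big)\qquad\text{on }[0,T).
\end{equation}
Moreover, the continuous function
\[
\mathcal N(t)\coloneqq\sup_{x\in\T^3}\int_{B_1}\frac{|\mathcal R(t,x+y)|}{|y|}\di y
\]
is integrable on $(0,T)$.
\end{lemma}

\begin{proof}
\textit{Step 1 ($L^2$-bound in space and time):} By \eqref{Q} and integration by parts,
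\[
\int\psi\,Q(\psi)=\int\Delta\psi\,|\nabla\psi|^2-\int\nabla^2\psi\,\nabla\psi\cdot\nabla\psi=\frac32\int\Delta\psi\,|\nabla\psi|^2\ge-\frac32\bar\theta\,\|\nabla\psi\|_2^2.
\]
By \eqref{energy3}, $\|\mathcal R\|_1\le C(1+\|\nabla^2\psi\|_2)$. Test \eqref{structure} with $-\psi$, and use Agmon's inequality $\|\psi\|_\infty^2\le C\|\nabla\psi\|_2\|\nabla^2\psi\|_2$. This gives
\[
\frac12\ddt\|\nabla\psi\|_2^2+c\|\nabla^2\psi\|_2^2\le C\|\nabla\psi\|_2^2+C\|\nabla\psi\|_2^{1/2}\|\nabla^2\psi\|_2^{1/2}\big(1+\|\nabla^2\psi\|_2\big).
\]
The inequalities of Young and Gronwall yield $\int_0^T\|\theta\|_2^2\di t\le C$.

\textit{Step 2 (Half a derivative):} Put
\[
Y=1+\|\theta\|_2^2,\qquad Z=\|\theta\|_{H^1},\qquad X(t)=1+\int_0^t\|\theta\|_{H^{1/2}}\di\sigma.
\]
By \eqref{memory}, $\|\nabla w\|_3\le C\|\nabla w\|_{H^{1/2}}\le CX$. We test \eqref{structure} with $\theta$. The Calder\'on--Zygmund inequality $\|\nabla^2\psi\|_3\le C\|\theta\|_3$ gives
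\[
\int\theta g\le C\big(1+\|\theta\|_3^3+\|\theta\|_6\|\nabla w\|_2\|\nabla w\|_3\big)\le C\big(1+\|\theta\|_3^3+ZX\big).
\]
Since $Z\le C(1+\|\nabla\theta\|_2)$, it follows that
\begin{equation}\label{YZ}
\dot Y+cZ^2\le C\big(\|\theta\|_3^3+X^2\big).
\end{equation}
As $\|\theta\|_3^3\le CY^{3/4}Z^{3/2}$, we deduce $\dot Y+cZ^2\le C(Y^3+X^2)$. Divide by $Y^2$ and integrate. Since $Y$ is integrable by Step~1 and $X$ is nondecreasing,
\[
\int_0^t\frac{Z^2}{Y^2}\di\sigma\le CX(t)^2.
\]
Now $\|\theta\|_{H^{1/2}}\le CY^{1/4}Z^{1/2}=C(Z^2/Y^2)^{1/4}Y^{3/4}$. By H\"older's inequality,
\[
X(t)\le1+C\Big(\int_0^t\frac{Z^2}{Y^2}\Big)^{1/4}\Big(\int_0^tY\Big)^{3/4}\le1+CX(t)^{1/2}.
\]
So $X$ is bounded on $[0,T)$, and \eqref{YZ} gives \eqref{L2ineq}.

\textit{Step 3 (The potential of the remainder):} Kato's inequality states that
\[
\int_{\R^3}\frac{|h(y)|^2}{|y|}\di y\le\frac\pi2\|h\|_{\dot H^{1/2}}^2,
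\]
see \cite{Her}. After multiplication by a cut-off, it gives $\int_{B_1}|h(x+y)|^2|y|^{-1}\di y\le C\|h\|_{H^{1/2}(\T^3)}^2$ for periodic $h$ and all $x$. By \eqref{structure} and the Cauchy--Schwarz inequality,
\[
\mathcal N\le C\big(1+\|\nabla w\|_{H^{1/2}}\big)\big(1+\|\nabla w\|_{H^{1/2}}+\|\theta\|_{H^{1/2}}\big)\le C\big(1+\|\theta\|_{H^{1/2}}\big).
\]
The right-hand side is integrable by Step~2.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3d}}

\begin{proof}
We show that $T<\infty$ contradicts \eqref{criterion}.

\textit{Step 1 (The thermal potential is small at small scales):} Let $\eps\in(0,1)$. By Lemma~\ref{lem:remainder}, there is $t_0<T$ with $\int_{t_0}^T(\mathcal N+1)\le\eps$. Set
\[
\delta(t)=\eps+\int_{t_0}^t(\mathcal N+1)\di\sigma\le2\eps.
\]
Let $\alpha$ be the exponent of Proposition~\ref{prop:max}. Choose $M>\|\theta(t_0)\|_\infty$ with $\alpha M\ge\sup_{t<T}\bar\theta(t)$. We claim that $P_s=k_s*\theta$ satisfies
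\begin{equation}\label{preserved}
P_s(t,x)<\delta(t)+Ms^\alpha\qquad\text{for all }t\in[t_0,T),\ x\in\T^3,\ s\in(0,1].
\end{equation}

Note that $P_s(t,\cdot)\le s^2\|\theta(t)\|_\infty$. So \eqref{preserved} holds at $t_0$, and on each compact time interval it holds for all sufficiently small $s$. If \eqref{preserved} fails, there is thus a first time $t_1>t_0$ at which equality is attained, say at $x_0$ and $r\in(0,1]$. At $(t_1,x_0)$ we then have
\[
\partial_tP_r\ge\dot\delta=\mathcal N+1,\qquad\nabla^2P_r\le0.
\]
Proposition~\ref{prop:max} applies to $\theta(t_1)$. Together with \eqref{structure} and \eqref{kernel}, it gives at the same point
\[
\partial_tP_r=\K:\nabla^2P_r+\gamma\,k_r*Q(\psi)+k_r*\mathcal R\le\mathcal N.
\]
This contradiction proves \eqref{preserved}. Hence there is $r=r(\eps)\in(0,1]$ with
\[
0\le P_r\le3\eps\qquad\text{on }[t_0,T)\times\T^3.
\]

\textit{Step 2 (Regularity):} By \eqref{kernel}, $\theta=-\Delta P_r+\eta_r*\theta$. The last term is bounded in terms of $r$ and $\bar\theta$. The same identity shows that $\|P_r\|_{H^3}\le C\|\theta\|_{H^1}$ with a universal constant. We apply the Gagliardo--Nirenberg inequality $\|\nabla^2h\|_3^3\le C\|h\|_\infty\|h\|_{H^3}^2$ \cite{Nir} to $h=P_r$. This yields
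\[
\|\theta\|_3^3\le C_2\,\eps\,\|\theta\|_{H^1}^2+C_\eps\qquad\text{on }[t_0,T),
\]
where $C_2$ is universal. We fix $\eps$ with $C_1C_2\eps\le c_1/2$. Then \eqref{L2ineq} gives
\[
\theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\]

By \eqref{memory}, $w$ is now bounded in $H^2$. Therefore
\[
\|g\|_2^2\le C\big(1+\|\theta\|_4^4\big)\le C\big(1+\|\nabla\theta\|_2^3\big).
\]
Testing \eqref{structure} with $-\Delta\theta$ gives
\[
\ddt\|\nabla\theta\|_2^2+c\|\nabla^2\theta\|_2^2\le C\big(1+\|\nabla\theta\|_2^3\big).
\]
Since $\|\nabla\theta\|_2$ is integrable in time, Gronwall's inequality shows that $\theta\in L^2(0,T;H^2)$. This contradicts \eqref{criterion}, so $T=\infty$.
\end{proof}

\end{document}
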